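# Szegő Limits and Bernoulli Actions on Compact Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rudolph and Schmidt proved that a $\mathbb Z^d$-action by automorphisms of a compact abelian group is Bernoulli if it has completely positive entropy. We remove the hypothesis that the compact group be abelian, and we allow every polycyclic-by-finite acting group. For compact abelian groups, we also treat many acting groups whose group rings are not Noetherian. In particular, among finitely generated abelian-by-polycyclic groups, the implication holds exactly for the virtually torsion-free ones. The proofs use the geometry of lattices and an analogue of Szegő's limit theorem.

## 1. Introduction

Let a countably infinite amenable group $G$ act by continuous automorphisms on a compact metrizable group $X$. The action preserves Haar measure. It has **completely positive entropy** (CPE) if all its nontrivial measurable factors have positive entropy. Every factor of a Bernoulli shift has CPE.

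For $G=\mathbb Z$, the converse is due to Katznelson (1971) for tori, and to Lind (1977) and Miles and Thomas (1978) in general. Lind, Schmidt and Ward (1990, Conjecture 6.8) proposed it for $\mathbb Z^d$. After a special case by Ward (1992), Rudolph and Schmidt (1995) proved the following.

**Theorem 1.1 (Rudolph–Schmidt).** *Every CPE action of $\mathbb Z^d$ by automorphisms of a compact metrizable abelian group is Bernoulli.*

This leaves two questions, according to which commutativity hypothesis one drops. For nonabelian $X$ and $d\ge2$, we know of no published proof; see Boyle and Schraudner (2008) for work on group shifts. For other amenable $G$, Hayes (2021) records the question as open. Special principal actions were shown to be Bernoulli by Hayes (2021), Lind and Schmidt (2022), and Li and Liu (2021). Our first theorem drops both hypotheses.

**Theorem 1.2.** *Every CPE action of an infinite polycyclic-by-finite group by automorphisms of a compact metrizable group, abelian or not, is a factor of a Bernoulli shift.*

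When $X$ is abelian, we can go well beyond polycyclic groups.

**Theorem 1.3.** *Suppose that the countably infinite group $G$ has a finite-index subgroup $G_q$ with a series $G_0\lhd G_1\lhd\cdots\lhd G_q$, where $G_0$ is torsion-free abelian and each $G_{i+1}/G_i$ is free abelian, possibly of infinite rank. Then every CPE action of $G$ by automorphisms of a compact metrizable abelian group is a factor of a Bernoulli shift.*

Examples include the free solvable groups, iterated wreath products of $\mathbb Z$, and the groups $BS(1,n)$. For a classical family of groups, including all finitely generated metabelian groups, this gives a complete answer.

**Theorem 1.4.** *An infinite finitely generated abelian-by-polycyclic group satisfies the conclusion of Theorem 1.3 iff it is virtually torsion-free.*

**Remark 1.5.** A free factor of a Bernoulli shift is isomorphic to a Bernoulli shift. If $G$ is torsion-free, every nontrivial factor is free, since each $g\ne1$ acts ergodically. Thus in that case our theorems give isomorphism to a Bernoulli shift. In general they cannot, because a finite normal subgroup may act trivially.

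We use Gram's formula, as does Lyons (2003), who treats a quotient of Toeplitz determinants as the Gram determinant of vectors projected away from the past. For integer vectors, such a Gram determinant measures the covolume of a quotient lattice. The relations between two adjacent slabs of $X$ form a lattice of this kind. The convergence in Szegő's theorem controls its covolume summably over dyadic scales.

We show that after a small gap is opened between the slabs, no sublattice of relations has small covolume, since it would generate a module with too little entropy. A covering theorem for lattices then lets us glue the slabs cheaply. The use of a gap goes back to Katznelson. The passage from nearly independent blocks to Bernoullicity is in the spirit of Rudolph and Schmidt.

Section 2 contains notation and facts about lattices, with one proof deferred to the appendix. Section 3 gives our form of Szegő's theorem, which Section 4 applies to two slabs. Section 5 passes from gluing to Bernoullicity. Theorems 1.3, 1.2 and 1.4 are proved in Sections 6, 7 and 8, respectively.

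## 2. General Notation and Lattices

A **group shift** is a closed subgroup $X\le U^G$ invariant under $(gx)_h:=x_{g^{-1}h}$, where $U$ is a compact Lie group, possibly finite. Write $X_W$ for its image in $U^W$. By the Peter–Weyl theorem, every action that we consider is an inverse limit of group shifts. When $X$ is abelian, we may take $U=\mathbb T^d$. Then $X$ is the annihilator of a submodule $J\le(\mathbb ZG)^d$ and is dual to $M:=(\mathbb ZG)^d/J$.

Følner sets $F$ will satisfy $|Fg\,\triangle\,F|=o(|F|)$. Haar entropy equals topological entropy (Deninger, 2006). For a $\mathbb ZG$-module $M$, the entropy of the dual action is
$$
h_G(M)=\sup_{S\subset M\text{ finite}}\ \lim_F\frac1{|F|}\log\Bigl|\sum_{g\in F}gS\Bigr| \tag{2.1}
$$
(Li and Thom, 2014). It is continuous on increasing unions and additive on short exact sequences (Li, 2012). Co-induction from a subgroup preserves entropy (Dooley and Zhang, 2012). Dually, so does induction of modules.

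We use only the following consequence of CPE.

> **(P)** Every quotient of $X$ by a proper closed invariant normal subgroup has positive entropy.

For a module, (P) says that every nonzero submodule has positive entropy. Condition (P) passes to quotients of $X$. It also passes to each subgroup $H\le G$. Indeed, if $X/Y$ is an $H$-quotient of zero entropy, then $X/\bigcap_g gY$ embeds in the co-induced action, so it has zero entropy.

A **Euclidean group** is a finitely generated abelian group $\Lambda$ with an inner product on $\Lambda\otimes\mathbb R$. Subgroups inherit the inner product. A quotient $\Lambda/\Lambda'$ receives that of the orthocomplement of $\Lambda'$. Write $\operatorname{rk}$ for rank over $\mathbb Z$, and put
$$
\delta(\Lambda):=\log\operatorname{covol}(\Lambda/\mathrm{tors})-\log|\mathrm{tors}|.
$$
The following facts are elementary.

* **(E1)** $\delta(\Lambda)=\delta(\Lambda')+\delta(\Lambda/\Lambda')$. This is Gram's formula.
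* **(E2)** If $\theta$ is a homomorphism of norm at most $a$, then $\delta(\theta\Lambda)\le\delta(\Lambda/\ker\theta)+\operatorname{rk}(\theta\Lambda)\log a$.
* **(E3)** $\delta(\Lambda_1+\Lambda_2)+\delta(\Lambda_1\cap\Lambda_2)\le\delta(\Lambda_1)+\delta(\Lambda_2)$. To see this, apply (E2) to $\Lambda_1\to(\Lambda_1+\Lambda_2)/\Lambda_2$.
* **(E4)** If $\Lambda$ is generated by vectors of norm at most $a$, then $\delta(\Lambda)\le\operatorname{rk}(\Lambda)\log a-\log|\mathrm{tors}|$.

Call $\Lambda$ **fine** if all its quotients have $\delta\le0$. A sum of fine subgroups is fine, by (E1) and (E2). Only finitely many subgroups have $\delta$ below a given bound, and a subgroup that minimizes $\delta$ is fine. Hence, if some subgroup has $\delta<0$, there is a nonzero fine subgroup.

**Lemma 2.1.** *There is an absolute constant $C_0$ with the following property. If every subgroup of $\Lambda$ has $\delta\ge0$, then $\Lambda$ is torsion-free, and every character of $\Lambda$ has the form $(\phi,\cdot)\bmod1$ with $\|\phi\|\le C_0\sqrt{\operatorname{rk}\Lambda}$.*

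This follows from results of Regev and Stephens-Davidowitz (2024) and Klartag and Lehec (2025); see the appendix.

Now let $N$ be a countable left-orderable amenable group. Then $\mathbb ZN$ is an Ore domain, so modules have a rank $\operatorname{rk}_N$, which is an integer for finitely generated modules. For a function $w$ of finite subsets of $N$, write $\operatorname{Lim}w(F)$ for the limit of $w(F)/|F|$ along Følner sequences. If a module $V$ is generated by a finitely generated subgroup $V_0$, then
$$
\operatorname{Lim}\ \operatorname{rk}\sum_{g\in F}gV_0=\operatorname{rk}_NV
$$
(see Elek, 2003). Other limits come from ordering the group, as in Helson and Lowdenslager (1958).

**Lemma 2.2.** *If $w$ is left-invariant and submodular, $w(\emptyset)=0$, and $w(F)\ge-C|F|$, then $\operatorname{Lim}w(F)$ exists and does not depend on the Følner sequence.*

*Proof.* Let $\iota$ be the infimum of $w(A\cup\{1\})-w(A)$ over finite $A\subset\{g:g<1\}$. Add the elements of $F$ in increasing order. Each increment lies between $\iota$ and $w(\{1\})$. For fixed $A$, all but $o(|F|)$ elements $g\in F$ satisfy $gA\subset F$, and their increments are at most $w(A\cup\{1\})-w(A)$. Thus the limit is $\iota$, which is finite by the lower bound on $w$. ∎

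## 3. A Szegő Limit Theorem for Modules

In this section and the next, $G=N\rtimes\langle t\rangle$, with $N$ as above and $t$ of infinite order. For $F\subseteq N$ and $I\subseteq\mathbb Z$, put $F\times I:=\{gt^i:g\in F,\ i\in I\}$. A subscript $I$ refers to the **slab** $N\times I$. The sets $F\times[1,n]$ are Følner in $G$ when $n\to\infty$ and $F$ is sufficiently invariant in terms of $n$.

Let $\Lambda$ be a fine Euclidean group and $P:=\bigoplus_{g\in G}g\Lambda$. Give $P\otimes\mathbb R$ a $G$-invariant inner product such that:

* it extends the inner product of $\Lambda$;
* different cosets of $N$ are orthogonal;
* its norm is equivalent to that of the orthogonal direct sum.

Let $J\le P$ be a submodule and $Q:=P/J$. For $W\subset G$, put
$$
P_W:=\bigoplus_{g\in W}g\Lambda,\qquad J_W:=J\cap P_W,\qquad Q_W:=P_W/J_W\subseteq Q.
$$
For finite $W$, the group $P_W$ is fine. For $\lambda\ge0$, define
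$$
u_\lambda(W):=\min_{Z\le J_W}\bigl[\lambda\operatorname{rk}(P_W/Z)-\delta(P_W/Z)\bigr].
$$
By (E1), $u_\lambda(W)=\lambda\operatorname{rk}P_W-\delta(P_W)+w_\lambda(W)$, where
$$
w_\lambda(W):=\min_{Z\le J_W}\bigl[\delta(Z)-\lambda\operatorname{rk}Z\bigr].
$$
Both $w_\lambda(W)$ and $\delta(P_W)$ are submodular in $W$ by (E3), and both are at least $-C|W|$. Lemma 2.2 therefore allows us to define
$$
u_\lambda(n):=\operatorname{Lim}u_\lambda(F\times[1,n]),\qquad r(n):=\operatorname{rk}_NQ_{[1,n]},\qquad v(n):=\sup_\lambda\,[u_\lambda(n)-\lambda r(n)].
$$
The first two are unchanged if the interval is translated, because conjugation by $t$ preserves Følner sequences. The last bracket is nonnegative and nondecreasing in $\lambda$. The function $r$ is integer-valued, nondecreasing and concave, with $r(0)=0$.

**Theorem 3.1.** *If $r(k)\le b<k$, then $v(k)\ge(k-b)\,h_G(Q)$.*

**Remark 3.2.** Take $N$ trivial, $\Lambda=\mathbb Z$ and $J=(f)$. Then $v(n)$ is half the logarithm of a Toeplitz determinant with symbol $|f|^2$. The concavity in the proof below is the monotonicity of Szegő's quotients. The parameter $\lambda$ serves to discard relations of very large norm near the boundary of $F$.

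*Proof of Theorem 3.1.* The quantity $\delta(P_{F\times I})$ is additive over $i\in I$, and $w_\lambda$ is submodular. Hence $u_\lambda(n)$ is concave in $n$. Its increments decrease to $s_\lambda:=\lim_nu_\lambda(n)/n\ge0$.

There is $n_0\le b$ such that $r(n)=r(n_0)$ for all $n\ge n_0$. Thus
$$
u_\lambda(k)\ge u_\lambda(n_0)+(k-n_0)s_\lambda\ge\lambda r(k)+(k-b)s_\lambda.
$$
It remains to show that $\sup_\lambda s_\lambda\ge h_G(Q)$.

In (2.1), it suffices to use images of finite symmetric generating sets $S\subset\Lambda$ containing $0$. Indeed, every finite subset of $Q$ lies in the image of some $\sum_{g\in E}gS$, and sums of its $W$-translates lie in the image of $\sum_{g\in WE}g(S+\cdots+S)$, with $|E|$ summands.

Let $Z$ attain the minimum in $u_\lambda(W)$, and put $m:=\operatorname{rk}(P_W/Z)\le|W|\operatorname{rk}\Lambda$. The elements of $\sum_{g\in W}gS$ have norm $O(\sqrt{|W|})$. The group $P_W/Z$ is generated by vectors of bounded norm, so its covering radius is $O(\sqrt m)$. Comparison of volumes shows that the logarithm of the size of the image of $\sum_{g\in W}gS$ in $P_W/Z$ is at most
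$$
-\delta(P_W/Z)+\frac m2\log\frac{C|W|}m\ \le\ u_\lambda(W)+Ce^{-2\lambda}|W|,
$$
where $C$ depends on $S$ but not on $\lambda$. The image in $Q$ is no larger. Take $W=F\times[1,n]$, pass to the limit, and let $\lambda\to\infty$. ∎

We record a consequence of the definitions. Suppose that $Z_F\le J_{F\times[1,k]}$ and that $P_{F\times[1,k]}/Z_F$ has rank $(r(k)+o(1))|F|$. Then
$$
\limsup_F\ |F|^{-1}\,\delta\bigl(P_{F\times[1,k]}/Z_F\bigr)\le-v(k). \tag{3.1}
$$

## 4. Two Slabs

Now let $P=(\mathbb ZG)^d$ with its standard inner product, so that $\delta(P_W)=0$. Let $M=P/J$, and let $X$ be its dual. Throughout this section, assume the **entropy gap**:
$$
h_G(M')\ge c>0\quad\text{for every nonzero submodule }M'\le M. \tag{4.1}
$$
The functions $r$, $u_\lambda$, $v$ will be those of $M$.

Each $v(n)$ is finite. To see this, choose a maximal $\mathbb ZN$-independent subset of $J_{[1,n]}$, take for $Z$ the span of its translates that lie in $F\times[1,n]$, and use (E4). Put
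$$
\Delta(L):=2v(L)-v(2L).
$$

There are integers $n_1\ge1$ and $a,b\ge0$ with $r(n)=an+b$ for $n\ge n_1$. For $L\ge n_1$, set $A:=(-L,0]$ and $B:=(0,L]$. For $j\in J_{A\cup B}$, let $j_A$ be its part in $P_A$, and put $\kappa(j):=j_A+J$. This gives
$$
J_{A\cup B}/(J_A\oplus J_B)\cong M_A\cap M_B,\qquad \operatorname{rk}_N(M_A\cap M_B)=2r(L)-r(2L)=b.
$$
Choose $y_1,\dots,y_b\in J_{(-n_1,n_1]}$ that are independent modulo $J_A\oplus J_B$ for $L=n_1$. They remain so for all $L\ge n_1$. Let $a_0\ge1$ bound their norms, and put $C_1:=b\log a_0+1$.

**Lemma 4.1.** *Fix $L\ge n_1$, and let $\lambda$ be sufficiently large. Let $Z_A$ and $Z_B$ attain the minima in $u_\lambda(F\times A)$ and $u_\lambda(F\times B)$. Put $W:=F\times(A\cup B)$ and $K_F:=J_W/(Z_A\oplus Z_B)$. Then, along a Følner sequence:*

1. *$Z_A$ contains every element of $J_{F\times A}$ of norm less than $e^\lambda$, and likewise for $Z_B$;*
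2. *the kernel of $\kappa:K_F\to M$ has rank $o(|F|)$;*
3. *every subgroup of $K_F$ has $\delta\ge-(\Delta(L)+C_1+o(1))|F|$, uniformly.*

*Proof.* If such an element were missing from $Z_A$, adjoining it would strictly decrease $\delta(Z_A)-\lambda\operatorname{rk}Z_A$, by (E1) and (E4). This proves (1).

Apply (1) to the translates of a maximal independent subset of $J_A$. For large $\lambda$, we get $\operatorname{rk}Z_A=\operatorname{rk}J_{F\times A}-o(|F|)$, and likewise for $B$. This proves (2), and also that $\operatorname{rk}K_F=(b+o(1))|F|$.

For (3), let $Z_A\oplus Z_B\le Z'\le J_W$. Let $Z$ be generated by $Z'$ and the $N$-translates of the $y_i$ that lie in $W$. Then $\operatorname{rk}Z=\operatorname{rk}J_W-o(|F|)$, and
$$
\delta(Z)\le\delta(Z')+(b\log a_0+o(1))|F|.
$$
For large $\lambda$, the definition of $u_\lambda$ gives
$$
\delta(Z)\ge u_\lambda(W)-\lambda\operatorname{rk}(P_W/Z)\ge(v(2L)-1-o(1))|F|.
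$$
On the other hand,
$$
\delta(Z_A)\le u_\lambda(F\times A)-\lambda\operatorname{rk}M_{F\times A}\le(v(L)+o(1))|F|,
$$
and the same holds for $Z_B$. Now (3) follows from (E1). ∎

Applied to the zero subgroup, (3) gives $\Delta(L)\ge-C_1$. The series $\sum_j2^{-j}\Delta(2^j)$ telescopes and $v\ge0$, so
$$
\sum_j2^{-j}|\Delta(2^j)|<\infty.
$$
Take $k=k(L):=\lceil C_2(|\Delta(L)|+1)\rceil$ with $C_2$ a large constant. Then
$$
k>b,\qquad (k-b)c>\Delta(L)+C_1+\tfrac b2\log(2k),\qquad\sum_j2^{-j}k(2^j)<\infty. \tag{4.2}
$$
From now on, $L$ is a large power of $2$, so that $k<L/2$. Open a gap by setting
$$
A':=(-L,-k],\qquad B':=(0,L-k].
$$

**Proposition 4.2.** *For every finite $F_0\subset N$, all subgroups of*
$$
K':=J_{F_0\times(A'\cup B')}\big/\bigl(J_{F_0\times A'}\oplus J_{F_0\times B'}\bigr)
$$
*have $\delta\ge0$. In particular, $M_{A'}\cap M_{B'}$ is torsion-free as an abelian group.*

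*Proof.* Suppose not. Then $K'$ has a nonzero fine subgroup $\Lambda$. The map $\kappa$ is injective on $K'$, so $Q:=\mathbb ZG\,\kappa(\Lambda)$ has entropy at least $c$. Write $Q=\tilde P/\tilde J$, where $\tilde P:=\bigoplus_gg\Lambda$.

Let $\iota$ represent each vector of $\Lambda\otimes\mathbb R$ by its shortest lift to $J_{F_0\times(A'\cup B')}\otimes\mathbb R$. This is a linear isometry. For $p=\sum_gg\,p_g\in\tilde P\otimes\mathbb R$, define
$$
\|p\|^2:=\frac12\sum_g\|p_g\|^2+\frac12\sum_{i\in\mathbb Z}\Bigl\|\sum_{g\in Nt^i}g\,\iota(p_g)\Bigr\|^2.
$$
This norm satisfies the hypotheses of Section 3. Let $\tilde r,\tilde v$ be the resulting functions for $Q$.

For $1\le i\le k$, we have $A'+i\subset A$ and $B'+i\subset B$. Hence $Q_{[1,k]}\subseteq M_A\cap M_B$ and $\tilde r(k)\le b$. Theorem 3.1 gives $\tilde v(k)\ge(k-b)c$.

Choose $\lambda$ as in Lemma 4.1, and so large that $J_{F_0\times A'}$ and $J_{F_0\times B'}$ are generated by vectors of norm less than $e^\lambda$. Given a Følner set $F$, let $F'$ consist of those $g\in F$ for which
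$$
gt^i\bigl(F_0\times(A'\cup B')\bigr)\subset W\qquad(1\le i\le k).
$$
Then $|F'|\sim|F|$. By Lemma 4.1(1), translating and summing representatives defines a homomorphism
$$
\theta:\tilde P_{F'\times[1,k]}\to K_F.
$$
Its norm is at most $\sqrt{2k}$, by Cauchy–Schwarz over the $k$ values of $i$.

The composite $\kappa\theta$ is the natural map onto $Q_{F'\times[1,k]}$. Thus $\ker\theta\le\tilde J$, and Lemma 4.1(2) shows that the image of $\theta$ has rank $(\tilde r(k)+o(1))|F|$. By (3.1) and (E2),
$$
\delta(\operatorname{im}\theta)\le\bigl(-(k-b)c+\tfrac b2\log(2k)+o(1)\bigr)|F|.
$$
This contradicts Lemma 4.1(3) and (4.2). Finally, $M_{A'}\cap M_{B'}$ is the increasing union of the torsion-free groups $\kappa(K')$. ∎

**Corollary 4.3.** *Let $y$ be an $N$-stationary random element of $X_{A'}\times X_{B'}$. There is an $N$-stationary coupling of $y$ with an $\mathbb R^d$-valued field $\phi$ on $N\times(A'\cup B')$ such that*
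$$
\phi\perp J_{A'}\oplus J_{B'},\qquad y-\phi\in X_{A'\cup B'},\qquad\sum_i\mathbb E\|\phi_{t^i}\|^2\le C_0^2\,b.
$$

*Proof.* For finite $F_0$, the point $y$ defines a character of $K'$. By Lemma 2.1, this character is represented by a vector $\phi$ that is orthogonal to $J_{F_0\times A'}\oplus J_{F_0\times B'}$ and has $\|\phi\|^2\le C_0^2\operatorname{rk}K'$. We may choose $\phi$ measurably. Along Følner sets,
$$
\operatorname{Lim}\operatorname{rk}K'=\operatorname{rk}_N(M_{A'}\cap M_{B'})\le b.
$$
Extend $\phi$ by zero, translate $(y,\phi)$ by the inverse of a uniform element of $F_0$, and take a weak limit. The second moments give tightness. Each required relation is a closed condition on finitely many coordinates, and it holds with probability tending to $1$. ∎

## 5. Stability

Give $U$ a bi-invariant metric $\rho\le1$ that is Riemannian at small distances. Call a group shift $X\le U^G$ **stable** if, for every $\epsilon>0$, there are a finite $E\subset G$ and $\eta>0$ such that the following holds. Every stationary $U$-valued process $y$ with $\mathbb P[y_E\notin X_E]<\eta$ has a stationary coupling with a random $x\in X$ satisfying $\mathbb E\rho(x_1,y_1)\le\epsilon$.

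We use these results of Ornstein and Weiss (1987) on free ergodic actions of infinite amenable groups:

* Free factors of Bernoulli shifts are Bernoulli.
* A finite-valued process is Bernoulli iff it is finitely determined.
* Such processes form a $\bar d$-closed class.
* An increasing union of Bernoulli factors is Bernoulli.

**Proposition 5.1.** *If $G$ is infinite, then an inverse limit of stable group shifts, with Haar measure, is a factor of a Bernoulli shift.*

*Proof.* Let $X$ be stable. Attach independently to each $g\in G$ a uniform label in $[0,1]$ and a Haar-random $z^g\in X$. Fix a finite set $F$. Let $c(g)$ be the element of $gF$ with least label, and put $y_g:=\bigl(c(g)\,z^{c(g)}\bigr)_g$. This process is a factor of an i.i.d. process.

The function $c$ is constant on $E$ with probability at least $|\bigcap_{g\in E}gF|/|\bigcup_{g\in E}gF|$, which can be made to exceed $1-\eta$. Hence $y$ can be coupled to some $x\in X$ within $\epsilon$.

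Given the labels, $y$ has Haar distribution on the product of the groups $X_W$ over the level sets $W$ of $c$. This product contains $X$. Thus, if $z$ is an independent Haar element of $X$, then $zy$ has the law of $y$, while $zx$ has Haar distribution. Bi-invariance shows that $(zx,zy)$ is a coupling within $\epsilon$.

Now code $U$ by a finite partition whose boundaries are null for the marginal of Haar measure, and adjoin independent fair bits to make the action free. The resulting process is a $\bar d$-limit of Bernoulli processes, so it is Bernoulli. Refine the partitions and pass to the inverse limit. ∎

**Lemma 5.2.** *A group shift $X$ is stable in each of the following cases:*

1. *a higher-block presentation of $X$ is stable, possibly after its alphabet is replaced by a closed subgroup;*
2. *$X$ is stable as a shift over a finite-index subgroup;*
3. *$X$ is co-induced from a stable shift over a subgroup $H$.*

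*Proof.* For (1), recode $y$, replace any symbol outside the smaller alphabet by the identity, couple, and decode. For (2), average the coupling over coset representatives. For (3), the coupling on $H$ gives an $H$-equivariant conditional law of $x_H$ given $y_H$. Apply it independently on every coset of $H$. ∎

Suppose that $G=N\rtimes\langle t\rangle$. Say that $X$ **glues** if there are numbers $\gamma(L)$ with $\sum_j2^{-j}\gamma(2^j)<\infty$ and the following property. For all large $L=2^j$, every $N$-stationary $y\in X_A\times X_B$ has an $N$-stationary coupling with some $x\in X_{A\cup B}$ such that
$$
\sum_{i\in A\cup B}\mathbb E\rho(x_{t^i},y_{t^i})\le\gamma(L).
$$

A stationary element of a smaller slab can always be extended stationarily to a larger one, by using Haar measure on the fibers. Therefore Corollary 4.3 and (4.2) show that *an abelian shift with an entropy gap glues*, with
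$$
\gamma(L)=2k(L)+C_0\sqrt{2bL}.
$$

**Proposition 5.3.** *If $X$ glues and every slab $X_{[1,L]}$ is stable over $N$, then $X$ is stable.*

*Proof.* Given $\epsilon$, choose a large $j_0$ with $\sum_{j\ge j_0}2^{-j}\gamma(2^j)<\epsilon$. For a $G$-stationary process $y$, let $\beta(L)$ be the infimum of
$$
\frac1L\sum_{i=1}^L\mathbb E\rho(x_{t^i},y_{t^i})
$$
over $N$-stationary couplings with $x\in X_{[1,L]}$. Stability of the slab supplies $E$ and $\eta$ that ensure $\beta(2^{j_0})\le\epsilon$.

Couple two adjacent slabs conditionally independently given $y$, and glue them. This gives $\beta(2L)\le\beta(L)+\gamma(L)/L$. Hence $\beta(2^j)<2\epsilon$ for all $j\ge j_0$. Extend the corresponding couplings to $X$, average their translates by $t^{-i}$ for $1\le i\le2^j$, and take a weak limit. The result is $G$-stationary and has cost at most $2\epsilon$. ∎

## 6. Compact Abelian Groups

To apply Section 4, we need the entropy gap. Let $G$ be left-orderable and amenable. Define $\operatorname{len}_G(M)$ to be the supremum of the number of positive-entropy factors in a finite chain of submodules of $M$. This is monotone under submodules and quotients, and subadditive in extensions. Say that $G$ has **finite length** if
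$$
\operatorname{len}_G(\mathbb ZG/\mathbb ZGf)<\infty\quad\text{for all }f\ne0.
$$

The modules $\mathbb ZG/\mathbb ZGf$ have finite entropy (Li and Thom, 2014). The torsion submodule of a finitely generated module embeds in a finitely generated torsion module: divide by a free submodule of full rank. Thus this torsion submodule has finite entropy, and it has finite length if $G$ does.

**Lemma 6.1.** *If $G$ has finite length, then every finitely generated module satisfying (P) has an entropy gap.*

*Proof.* A submodule of positive rank has infinite entropy. In the torsion submodule, take a chain with the greatest possible number of positive-entropy factors. Every submodule of a factor has either zero entropy or the entropy of the whole factor. By additivity, the entropies of submodules take only finitely many values. ∎

**Lemma 6.2.** *Let $G=N\rtimes\langle t\rangle$, and let $f=\sum_{i=0}^mt^{-i}f_i$ with $f_i\in\mathbb ZN$ and $f_0\ne0$. Then*
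$$
\operatorname{len}_G(\mathbb ZG/\mathbb ZGf)\le m+\operatorname{len}_N(\mathbb ZN/\mathbb ZNf_0).
$$

*Proof.* We have $\operatorname{rk}_N(\mathbb ZG/\mathbb ZGf)\le m$. So in any chain of left ideals containing $f$, at most $m$ factors have positive rank over $N$.

Consider another factor $Q=J'/J$. Let $T_n\le T'_n\le\mathbb ZN$ consist of the level-zero parts of the elements of $J_{(-n,0]}$ and $J'_{(-n,0]}$. These ideals increase to ideals $T\le T'$, and they contain $f_0$ when $n>m$. Put $Q_n:=J'_{(-n,0]}/J_{(-n,0]}$. This is a torsion submodule of a finitely generated $\mathbb ZN$-module, so it has finite entropy.

Filtering by levels gives $h_N(Q_n)=\sum_{j\le n}h_N(T_j'/T_j)$. The summands converge to $h_N(T'/T)$. Every finite subset of $Q$ lies in a translate of some $Q_n$, so (2.1), applied to the sets $F\times(-n,0]$, yields
$$
h_G(Q)\le\lim_n h_N(Q_n)/n=h_N(T'/T).
$$
Thus each remaining positive-entropy factor gives a positive-entropy factor in a chain of left ideals of $\mathbb ZN$ containing $f_0$. ∎

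**Lemma 6.3.** *The group $G_q$ of Theorem 1.3 has finite length.*

*Proof.* First, if $G=\bigcup_nH_n$ is an increasing union and $f\in\mathbb ZH_0$, then
$$
\operatorname{len}_G(\mathbb ZG/\mathbb ZGf)\le\sup_n\operatorname{len}_{H_n}(\mathbb ZH_n/\mathbb ZH_nf). \tag{6.1}
$$
Indeed, in each positive-entropy factor of a chain, choose an element that generates a positive-entropy submodule. Choose $H_n$ large enough to support representatives of these elements, and intersect the chain with $\mathbb ZH_n$. Since induction preserves entropy, those factors still have positive entropy.

A free abelian extension of $G_i$ is an increasing union of successive extensions by $\mathbb Z$. Once $f$ is supported in one of them, Lemma 6.2 with $m=0$ shows that later steps do not increase its length. It therefore suffices to treat the abelian group $G_0$.

For $\mathbb Z^d$, the length of $f$ is its number of irreducible factors of positive Mahler measure, counted with multiplicity (Lind, Schmidt and Ward, 1990). By (6.1), it suffices to bound this number for $f(x_1^n,\dots,x_d^n)$, uniformly in $n$. We may suppose that $f$ is irreducible and nonconstant and has positive Mahler measure.

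Let $K$ be the fraction field of $\mathbb Z[x^{\pm1}]/(f)$. The $x_i$ are multiplicatively independent in $K$, since otherwise $f$ would divide some $x^{\mathbf a}-1$. As $K$ is finitely generated, $K^\times$ is free abelian modulo its finite group of roots of unity, whose order we call $w$. Hence there is $c_1$ such that $x^{\mathbf a}\in K^{\times n}$ implies $n\mid c_1\mathbf a$.

If $x^{\mathbf a}$ is an $n$th power in $K(\mu_n)$, then $Y^n-x^{\mathbf a}$ has abelian splitting field over $K$. By Schinzel (1977, Theorem 2), it follows that $x^{w\mathbf a}\in K^{\times n}$. Kummer theory now gives
$$
[K(\mu_n,x_1^{1/n},\dots,x_d^{1/n}):K(\mu_n)]\ge(n/c_1w)^d.
$$
The irreducible factors of $f(x_1^n,\dots,x_d^n)$ correspond to the fields that make up the $n^d$-dimensional algebra $K[y]/(y_i^n-x_i)_{i\le d}$. Each of these fields has degree at least $(n/c_1w)^d$ over $K$. So there are at most $(c_1w)^d$ factors. ∎

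*Proof of Theorem 1.3.* Call a group **good** if all its abelian group shifts satisfying (P) are stable. The trivial group is good. By Proposition 5.1 and Lemma 5.2(2), it suffices to show that $G_q$ is good.

The group $G_q$ is built from the trivial group by extensions by $\mathbb Z$ and increasing unions. All groups in this construction are left-orderable and amenable, and they have finite length by Lemma 6.3.

Suppose that $G=N\rtimes\mathbb Z$ with $N$ good. A shift satisfying (P) has an entropy gap by Lemma 6.1, so it glues. Its slabs satisfy (P) over $N$, so they are stable. Proposition 5.3 shows that $G$ is good.

Suppose that $G=\bigcup_nH_n$ is infinite and each $H_n$ is good. Let $M=(\mathbb ZG)^d/J$ satisfy (P), and put $M^n:=(\mathbb ZG)^d/\mathbb ZG\,J_{H_n}$. The dual of $M^n$ is co-induced from $X_{H_n}$, which satisfies (P). It is therefore stable by Lemma 5.2(3). By Proposition 5.1, $M^n$ satisfies (P).

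The ranks of the $M^n$ are eventually constant, say for $n\ge n_0$. The kernels of $M^{n_0}\to M^n$ then form an increasing chain in the torsion submodule of $M^{n_0}$, which has finite length. Thus, for large $n$, the kernel of $M^n\to M^{n+1}$ has zero entropy, and so it is zero. Hence $M=M^n$ for large $n$, and $X$ is stable. ∎

## 7. Nonabelian Compact Groups

We use the descending chain condition of Kitchens and Schmidt (1989): if $G$ is polycyclic-by-finite and $U$ is a compact Lie group, then every decreasing sequence of closed invariant subgroups of $U^G$ is eventually constant.

*Proof of Theorem 1.2.* We show that every group shift satisfying (P) is stable. By Lemma 5.2(2), we may suppose that $G$ is poly-$\mathbb Z$. We use induction on the Hirsch length, the trivial group being immediate. Write $G=N\rtimes\langle t\rangle$. By Proposition 5.3, it is enough to show that $X$ glues.

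Let $X'$ be the closure of the commutator subgroup of $X$, and let $M$ be the dual of $X/X'$. The chain condition shows that $M$ is finitely generated. By Lemma 5.2(1), we may suppose that $X_{\{1\}}=U$ and that $M$ is generated by characters depending only on the coordinate at $1$.

Let $\chi:U\to\mathbb T^d$ be given by generators of the character group of $U$, and apply $\chi$ coordinatewise. On $X$, its kernel is $X'$ and its image is the dual of $M$. The module $M$ satisfies (P), so it has an entropy gap and Section 4 applies to it. We need three further facts.

*Characters are localized.* There is $c_0$ such that, for all sufficiently long intervals $I$, every character of $X$ that factors through $X_I$ lies in $M_{I+[-c_0,c_0]}$.

To prove this, consider the level-zero parts of those elements of $X'$ that are trivial on levels $[-n,-1]$. These form a decreasing sequence of $N$-shifts, which is constant from some $n_2$ on. It follows, by adding one level at a time, that a configuration on $I$ belongs to $X'_I$ as soon as each block of $n_2+1$ consecutive levels is a block of $X'$.

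Next, consider the restrictions to $[0,n_2]$ of those $x\in X$ with $\chi(x)=0$ on levels $[-n,n_2+n]$. By compactness, these $N$-shifts decrease to $X'_{[0,n_2]}$. They reach it at some $n=c_0$. Thus, if $\chi(x)=0$ on $I+[-c_0,c_0]$, then $x_I\in X'_I$, and every character of $X_I$ kills $x$. Duality gives the claim.

*Simple quotients are localized.* Let $\pi:X\to S$ be a continuous surjection onto a finite nonabelian simple group or a connected centerless simple Lie group. If $\pi$ factors through $X_W$, then it factors through finitely many coordinates in $W$. In fact, it factors through one of them. Otherwise, the kernels of these coordinates would all map onto $S$, and so would their iterated commutator. But that commutator lies in the intersection of the kernels.

Let $D(\pi)$ be the set of coordinates through which $\pi$ factors. The group $U$ has only finitely many normal subgroups with a quotient of this kind. Therefore the subgroups $\ker\pi$ lie in finitely many $G$-orbits, and $D(\pi)$ is a finite union of cosets of the stabilizer of $\ker\pi$.

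This stabilizer acts equicontinuously on $S$. If it were infinite, that action would have zero entropy, contrary to (P) for the stabilizer. Hence the sets $D(\pi)$ are finite, and there are only finitely many up to translation. After enlarging $c_0$, we may suppose that the levels of each $D(\pi)$ differ by less than $c_0$.

*Real corrections lift.* Let $\mathfrak z$ be the Lie algebra of the center of $U$. The derivative $d\chi$ maps $\mathfrak z$ isomorphically onto the Lie algebra of $\chi(U)$. For a vector $\phi$ in the latter, put
$$
\sigma(\phi):=\exp\bigl((d\chi|_{\mathfrak z})^{-1}\phi\bigr).
$$
Then $\chi(\sigma(\phi))=\phi\bmod1$ and $\rho(\sigma(\phi),1)\le C\|\phi\|$. We claim that if a real field $\phi$ on $N\times I$ is orthogonal to $J_I$, then $(\sigma(\phi_g))_g\in X_I$.

For finite $W\subset N\times I$, the restriction of $\phi$ lies in the Lie algebra of $\chi(X_W)$. Lift it to the Lie algebra of $X_W$ and average under the adjoint action of $X_W$. Since $X_W$ maps onto each coordinate, all coordinates of the averaged lift lie in $\mathfrak z$. Its exponential is therefore $(\sigma(\phi_g))_{g\in W}$, which proves the claim.

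We can now glue. Remove $c_0$ levels from both ends of $A'$ and of $B'$, obtaining $A''$ and $B''$. Let $K$ be the quotient of $X$ by the product of the kernels of $X\to X_{A''}$ and $X\to X_{B''}$. By Goursat's lemma, a pair in $X_{A''}\times X_{B''}$ belongs to $X_{A''\cup B''}$ iff its two images in $K$ agree.

The characters of $K$ lie in $M_{A'}\cap M_{B'}$, which is torsion-free by Proposition 4.2. So $K$ has no nontrivial finite cyclic quotient. By the second fact, it has no finite nonabelian simple quotient either. Thus $K$ is connected. It also has no simple Lie quotient, so $K$ is abelian.

Given an $N$-stationary $y\in X_{A'}\times X_{B'}$, apply Corollary 4.3 to $\chi(y)$, and put
$$
y'_g:=y_g\,\sigma(\phi_g)^{-1}.
$$
Then $y'\in X_{A'}\times X_{B'}$ and $\chi(y')\in\chi(X)_{A'\cup B'}$. Consequently, every character of $K$ takes the same value on the two halves of $y'$. Since $K$ is abelian, the restriction of $y'$ to $A''\cup B''$ lies in $X_{A''\cup B''}$. Extend it stationarily to $X_{A\cup B}$. The total cost is at most
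$$
2k(L)+4c_0+C\,C_0\sqrt{2bL}.
$$
By (4.2), $X$ glues. ∎

## 8. Acting Groups with Torsion

**Proposition 8.1.** *Let $G$ be a countable amenable group that contains an infinite direct sum of nontrivial finite groups. Then some group shift $X\le\mathbb F_2^G$ has CPE but is not a factor of a Bernoulli shift.*

*Proof.* By grouping summands, we shall choose finite subgroups $\Gamma_n=\Gamma_{n-1}\times H_n\times H_n'$, where $\Gamma_0$ is trivial and $H_n'$ is not. We also define invariant subspaces $Y_n\le Z_n\le\mathbb F_2^{\Gamma_n}$, starting with $Y_0=0$ and $Z_0=\mathbb F_2$.

View a function on $\Gamma_n$ as a map $H_n\times H_n'\to\mathbb F_2^{\Gamma_{n-1}}$. Let $Z_n$ consist of the $Z_{n-1}$-valued maps that, modulo $Y_{n-1}$, do not depend on the $H_n'$-coordinate. Let $Y_n$ consist of those that are constant modulo $Y_{n-1}$. By induction,
$$
\dim(Z_n/Y_n)\le2^{-n}|\Gamma_n|.
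$$

Let $\alpha_n$ be the mean normalized Hamming distance from a uniform element of $Z_n$ to $Y_n$. Thus $\alpha_0=1/2$. Such an element gives independent uniform classes $z_h\in Z_{n-1}/Y_{n-1}$ for $h\in H_n$. Its distance to $Y_n$ is
$$
\min_{z\in Z_{n-1}/Y_{n-1}}\ \frac1{|H_n|}\sum_{h\in H_n}\operatorname{dist}(z_h-z,\,Y_{n-1}).
$$
By the law of large numbers, $\alpha_n\to\alpha_{n-1}$ as $|H_n|\to\infty$. Choose the $H_n$ so large that $\alpha_n\ge1/4$ for all $n$.

Let $X$ consist of the configurations whose restriction to every coset $g\Gamma_n$, translated back to $\Gamma_n$, lies in $Z_n$, for every $n$. Let $X^n$ be the shift co-induced from $Y_n$. Then $X^n\le X^{n+1}\le X$, and both $X^{n+1}$ and $X$ restrict onto $Z_n$ on $\Gamma_n$. Both are products over the cosets of $\bigcup_n\Gamma_n$. It follows that the Haar measures of the $X^n$ converge weakly to that of $X$. Also,
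$$
0\le h_G(X)-h_G(X^n)\le2^{-n}\log2.
$$

The finitely supported points are dense in the expansive shift $X$, so $X$ has CPE (Chung and Li, 2015). Suppose that $X$ were a factor of a Bernoulli shift. After independent fair bits are adjoined, it would be finitely determined. The mixing processes $X^n$ would then converge to $X$ in $\bar d$. But restriction to $\Gamma_n$ shows that their $\bar d$-distance from $X$ is at least $\alpha_n\ge1/4$. ∎

*Proof of Theorem 1.4.* Let $V\lhd G$ be abelian with $G/V$ polycyclic, and let $T$ be the torsion subgroup of $V$. By Hall (1954), $V$ is a Noetherian $\mathbb Z[G/V]$-module, so $T$ has bounded exponent.

If $T$ is infinite, it contains an infinite direct sum of cyclic groups of prime order. Then $G$ is not virtually torsion-free, and Proposition 8.1 applies.

Suppose that $T$ is finite. The group $G$ is residually finite by a theorem of Jategaonkar and Roseblade (see Roseblade, 1976). So some finite-index subgroup meets $T$ trivially and has poly-$\mathbb Z$ image in $G/V$. This subgroup is torsion-free, and Theorem 1.3 applies. ∎

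We do not know whether the conclusion of Theorem 1.3 holds for every torsion-free amenable group, nor whether that theorem extends to nonabelian $X$.

## 9. Appendix

A lattice is called *stable* in the geometry of numbers if it has covolume $1$ and all its sublattices have covolume at least $1$. The dual of such a lattice is again stable.

Regev and Stephens-Davidowitz (2024, Section 6) proved that a stable lattice of rank $n$ has covering radius at most $CL_n\sqrt n$. Here $C$ is absolute, and $L_n$ is the supremum of the isotropic constants of symmetric convex bodies of dimension at most $n$. Klartag and Lehec (2025) proved that $\sup_nL_n<\infty$. Thus the covering radius is at most $C_0\sqrt n$ for an absolute constant $C_0$.

*Proof of Lemma 2.1.* We follow the canonical filtration of a lattice (see Grayson, 1984). A nonzero finite subgroup has $\delta<0$, so $\Lambda$ is torsion-free. Proceed by induction on its rank.

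Choose a nonzero subgroup $\Lambda_1$ that minimizes $s:=\delta(\Lambda_1)/\operatorname{rk}\Lambda_1$. Then $s\ge0$ and $e^{-s}\Lambda_1$ is stable. Hence the dual of $\Lambda_1$ has covering radius at most $C_0\sqrt{\operatorname{rk}\Lambda_1}$. A given character therefore agrees on $\Lambda_1$ with $(\phi_1,\cdot)$ for some $\phi_1\in\Lambda_1\otimes\mathbb R$ of at most this norm.

The difference of the two characters is a character of $\Lambda/\Lambda_1$. By (E1) and the minimality of $s$, every subgroup of this quotient has $\delta\ge0$. By induction, the difference is represented by a vector $\phi_2\perp\Lambda_1$ with $\|\phi_2\|^2\le C_0^2\operatorname{rk}(\Lambda/\Lambda_1)$. Take $\phi:=\phi_1+\phi_2$. ∎

## References

Boyle, M. and Schraudner, M. (2008). $\mathbb Z^d$ group shifts and Bernoulli factors. *Ergodic Theory Dynam. Systems* 28.

Chung, N.-P. and Li, H. (2015). Homoclinic groups, IE groups, and expansive algebraic actions. *Invent. Math.* 199.

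Deninger, C. (2006). Fuglede–Kadison determinants and entropy for actions of discrete amenable groups. *J. Amer. Math. Soc.* 19.

Dooley, A. H. and Zhang, G. (2012). Co-induction in dynamical systems. *Ergodic Theory Dynam. Systems* 32.

Elek, G. (2003). The rank of finitely generated modules over group algebras. *Proc. Amer. Math. Soc.* 131.

Grayson, D. R. (1984). Reduction theory using semistability. *Comment. Math. Helv.* 59.

Hall, P. (1954). Finiteness conditions for soluble groups. *Proc. London Math. Soc.* (3) 4.

Hayes, B. (2021). Harmonic models and Bernoullicity. *Compos. Math.* 157.

Helson, H. and Lowdenslager, D. (1958). Prediction theory and Fourier series in several variables. *Acta Math.* 99.

Katznelson, Y. (1971). Ergodic automorphisms of $T^n$ are Bernoulli shifts. *Israel J. Math.* 10.

Kitchens, B. and Schmidt, K. (1989). Automorphisms of compact groups. *Ergodic Theory Dynam. Systems* 9.

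Klartag, B. and Lehec, J. (2025). Affirmative resolution of Bourgain's slicing problem using Guan's bound. *Geom. Funct. Anal.* 35.

Li, H. (2012). Compact group automorphisms, addition formulas and Fuglede–Kadison determinants. *Ann. of Math.* 176.

Li, H. and Liu, K. (2021). Bernoullicity of lopsided principal algebraic actions. arXiv:2108.09907.

Li, H. and Thom, A. (2014). Entropy, determinants, and $L^2$-torsion. *J. Amer. Math. Soc.* 27.

Lind, D. (1977). The structure of skew products with ergodic group automorphisms. *Israel J. Math.* 28.

Lind, D. and Schmidt, K. (2022). New examples of Bernoulli algebraic actions. *Ergodic Theory Dynam. Systems* 42.

Lind, D., Schmidt, K. and Ward, T. (1990). Mahler measure and entropy for commuting automorphisms of compact groups. *Invent. Math.* 101.

Lyons, R. (2003). Szegő limit theorems. *Geom. Funct. Anal.* 13.

Miles, G. and Thomas, R. K. (1978). Generalized torus automorphisms are Bernoullian. In *Studies in Probability and Ergodic Theory*. Academic Press.

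Ornstein, D. S. and Weiss, B. (1987). Entropy and isomorphism theorems for actions of amenable groups. *J. Analyse Math.* 48.

Regev, O. and Stephens-Davidowitz, N. (2024). A reverse Minkowski theorem. *Ann. of Math.* 199.

Roseblade, J. E. (1976). Applications of the Artin–Rees lemma to group rings. *Symposia Math.* 17.

Rudolph, D. J. and Schmidt, K. (1995). Almost block independence and Bernoullicity of $\mathbb Z^d$-actions by automorphisms of compact abelian groups. *Invent. Math.* 120.

Schinzel, A. (1977). Abelian binomials, power residues and exponential congruences. *Acta Arith.* 32.

Ward, T. B. (1992). The Bernoulli property for expansive $\mathbb Z^2$ actions on compact groups. *Israel J. Math.* 79.
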